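\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\newtheorem*{dual}{Dual Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\title{A Schl\"afli formula for convex cores of hyperbolic manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Consider a geometrically finite hyperbolic manifold $M=\HH^n/\Gamma$ of dimension $n\ge3$, with $\Gamma$ non-elementary. Its \emph{convex core} $C_M$ is the quotient of the convex hull of the limit set of $\Gamma$. When $n=3$, Bonahon \cite{Bo1} proved that the volume $V_t$ of the convex core has a right derivative along every differentiable cusp-preserving deformation $M_t$. He showed that $\dot V_0=\frac12l_0(\dot b_0)$, half the length of the derivative of the bending lamination. We extend this theorem to every dimension.

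The model is the Schl\"afli formula $(n-1)\dot V=\sum_F\vol(F)\,\dot\theta(F)$ for polyhedra in $\HH^n$, where $F$ ranges over the faces of codimension $2$ and $\theta(F)$ is the external angle. It has a version for smooth hypersurfaces, due to Rivin and Schlenker \cite{RiS}, and versions for higher curvatures, due to Schlenker and Souam \cite{ScS}. For convex cores, Krasnov and Schlenker \cite{KrS} deduced from Bonahon's theorem a formula for the dual volume, which Mazzoli \cite{Maz} reproved using equidistant surfaces. The related rigidity problems are treated in \cite{DS1,DS2,Dul}. All of this work on convex cores is $3$--dimensional. For $n\ge4$ we know of no earlier result giving even the existence of $\dot V_0$.

The difficulty is that $\partial C_M$ is no longer a pleated surface. Its faces of every dimension may carry curvature, and there is no space of measured laminations in which to differentiate the bending. The total amount of bending still makes sense. The $r$--neighborhood of $C_{M_t}$ has volume
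\[
V_t+W_0(t)\,r+\tfrac12W_1(t)\,r^2+O(r^3),
\]
and we call $\vol_t(b_t)=W_1(t)$ the \emph{volume of the bending}. For a polyhedron it is $\sum\vol(F)\theta(F)$, and for a $3$--dimensional convex core it is the length of the bending lamination. The quantity $\sum\theta(F)\frac{d}{dt}\vol(F)$ also has a counterpart for convex cores. This is the \emph{stretching} $S_1$, an explicit integral over $\partial C_M$ given in (6) below. Following the Leibniz rule, we put
\[
\vol_0(\dot b_0)=\frac{d}{dt^+}\vol_t(b_t)\Big|_{t=0}-S_1 .
\]
For polyhedra this is $\sum\vol(F)\dot\theta(F)$. For $n=3$ we show in \S4 that it is Bonahon's length $l_0(\dot b_0)$.

A deformation is \emph{axial} if, for each cusp, the Euclidean subspace on which the cusp group acts cocompactly moves differentiably; see \S2. The translation and rotation parts of the parabolics are both allowed to vary. Every deformation of a convex cocompact manifold is axial, and so is every cusp-preserving deformation of an orientable $3$--manifold.

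\begin{main}
Let $M_t$ be an axial deformation of a geometrically finite hyperbolic $n$--manifold, $n\ge3$. Then the volume $V_t$ of the convex core and the volume $\vol_t(b_t)$ of its bending have right derivatives at $t=0$, and
\[
\dot V_0=\frac1{n-1}\vol_0(\dot b_0).
\]
\end{main}

We obtain the higher Schl\"afli formulas for convex cores at the same time. One of them is especially simple. In every dimension, $\partial C_{M_t}$ carries a canonical geodesic current $\beta_t$, which is the bending lamination when $n=3$. There is also a \emph{dual volume} $Q_{n-2}(t)$, defined in (12), which equals $l_t(b_t)-2V_t$ when $n=3$.

\begin{dual}
Along an axial deformation, the right derivative of $Q_{n-2}(t)$ at $t=0$ equals that of the length in $M_t$ of the fixed current $\beta_0$.
\end{dual}

Bonahon observed that the left and right derivatives of $V_t$ can differ. Corollary 7 computes their difference, and shows that the left one never exceeds the right one.

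A hypothesis on the cusps is unavoidable. In \S5 we give an analytic deformation in dimension $3$ that opens a cusp and has $\dot V_0=+\infty$. For every $n\ge4$, we give an analytic deformation in which all parabolics stay parabolic and $V_t$ is discontinuous. So the word-for-word extension of Bonahon's statement to higher dimensions is false. We do not claim that axiality is necessary for an individual deformation.

The proof uses no pleated surfaces, and is independent of \cite{Bo1} even when $n=3$. By the Steiner formula, recalled in \S1, all the quantities above are integrals of functions of the distance to the convex core. This distance is a minimum of differentiable functions, which lets us differentiate it in \S2. In \S3, a divergence identity turns the result into the Schl\"afli formulas.

\section*{\S1. Curvature measures of convex hulls}

We use the hyperboloid model $\HH^n\subset\R^{n,1}$, and identify points at infinity with null vectors of first coordinate $1$. Let $\Lambda$ be the limit set of $\Gamma$ and $K$ its convex hull. Let $\delta$ be the distance to $K$, let $\pi:\HH^n\to K$ be the nearest point retraction, and put $N_r=\{\delta\le r\}$. Geometric finiteness implies that $N_r/\Gamma$ has finite volume \cite{Bw1}.

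The following description is classical; see \cite{EpM,Koh}. The map $\pi$ is $1$--Lipschitz, and $\delta$ is locally $C^{1,1}$ outside $K$. The hypersurface $\Sigma=\{\delta=1\}$ parametrizes the pairs $(p,u)$ where $p\in K$ and $u$ is an outer unit normal to $K$ at $p$. The formula
\[
q=\cosh r\;p+\sinh r\;u
\]
gives a locally bi-Lipschitz parametrization of $\HH^n-K$ by $\Sigma\times\left]0,\infty\right[$, in which $\nabla\delta=\sinh r\;p+\cosh r\;u$.

At almost every point, $\Sigma$ has an orthonormal frame $e_1,\dots,e_{n-1}$ of principal directions, orthogonal to $p$ and $u$. In this frame,
\[
dp(e_i)=\lambda_ie_i,\qquad du(e_i)=\kappa_ie_i,\qquad \lambda_i\cosh1+\kappa_i\sinh1=1 .
\]
Convexity gives $\la p-p',u-u'\ra\ge0$ for any two pairs, so $\lambda_i,\kappa_i\ge0$. Put $J_i=\lambda_i\cosh r+\kappa_i\sinh r$, and let $d\sigma$ be the area element of $\Sigma$. At the point $q$,
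\begin{equation}
d\vol=\prod_iJ_i\;d\sigma\,dr,\qquad d\pi(e_i)=\frac{\lambda_i}{J_i}e_i,\qquad d\pi(\nabla\delta)=0. \tag{1}
\end{equation}

The \emph{curvature measures} $\mu_j$ on $\Sigma$, and the measures $T_j(\psi)$ attached to a field $\psi$ of quadratic forms, are defined by
\begin{equation}
\begin{aligned}
\sum_js^j\mu_j&=\prod_i(\lambda_i+s\kappa_i)\,d\sigma,\\
\sum_js^jT_j(\psi)&=\sum_i\psi(e_i)\,\lambda_i\prod_{l\ne i}(\lambda_l+s\kappa_l)\,d\sigma .
\end{aligned}\tag{2}
\end{equation}
They are $0$ for indices that do not occur. For a polyhedron, $\mu_j$ is the volume of the faces of codimension $j+1$, weighted by their external solid angles, and $T_j(\psi)$ is $\mu_j$ times the trace of $\psi$ along these faces. Unless a domain is indicated, these measures are integrated over $\Sigma/\Gamma$. Put $W_j=\int\mu_j$.

Throughout, $F$ is a smooth function on $[0,\infty[$ that vanishes on $[1,\infty[$, and
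\[
I_j(F)=\int_0^1F(r)\cosh^{n-1-j}r\,\sinh^jr\,dr,\qquad 0\le j\le n-1.
\]
If $V=\vol(C_M)$, then (1) gives the Steiner formula
\begin{equation}
\int_MF(\delta)=F(0)\,V+\sum_jW_j\,I_j(F). \tag{3}
\end{equation}
The functionals $F(0),I_0(F),\dots,I_{n-1}(F)$ are linearly independent, because the powers of $\tanh r$ are. For numbers $x_0,\dots,x_{n-1}$, with $x_{-1}=x_n=0$, integration by parts gives
\begin{equation}
-\sum_jx_jI_j(F')=x_0F(0)+\sum_j\bigl((n-j)x_{j-1}+(j+1)x_{j+1}\bigr)I_j(F). \tag{4}
\end{equation}

So far $K$ could have been any convex set. The next lemma uses that it is the hull of a set at infinity.

\begin{lemma}
The measure $\mu_{n-1}$ vanishes. There is a $\Gamma$--invariant measure $\beta$ on the set of complete geodesics contained in $\partial K$ such that, for every compactly supported continuous field $\psi$ of quadratic forms on $\HH^n$, evaluated at $p$,
\[
\int_\Sigma T_{n-2}(\psi)=\int\!\!\int_g\psi\bigl(g'(s)\bigr)\,ds\,d\beta(g).
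\]
\end{lemma}

\begin{proof}
The set $K$ has no extreme point in $\HH^n$. So for each $(p,u)\in\Sigma$, the point $p$ is interior to a segment of the face $K\cap u^\perp$. Moving $p$ along this segment does not change $u$. We can therefore number the $e_i$ so that $\kappa_1=0$. Then
\[
\mu_{n-1}=0,\qquad \mu_{n-2}=\frac{\kappa_2\cdots\kappa_{n-1}}{\cosh1}\,d\sigma,\qquad T_{n-2}(\psi)=\psi(e_1)\,\mu_{n-2}.
\]

Let $D=u(\Sigma)$, a subset of de Sitter space. Let $H$ be the Euclidean support function of $\Lambda\subset S^{n-1}$. Every $u\in D$ is a positive multiple of a vector $(H(\theta),\theta)$, with $\theta$ in one of the hyperplanes $\theta_i=\pm1$ of $\R^n$. Since $u^\perp$ contains two points of $\Lambda$, the restriction of $H$ to this hyperplane is not differentiable at $\theta$. The non-differentiability set of a convex function on $\R^{n-1}$ is countably $(n-2)$--rectifiable \cite{Alb}. Hence so is $D$.

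We apply the coarea formula for Lipschitz maps between rectifiable sets \cite[3.2.22]{Fed} to $u:\Sigma\to D$. It says that almost every fiber is $1$--rectifiable, and that the $(n-2)$--Jacobian times $d\sigma$ is the integral over $D$ of length along the fibers. It also says that, at almost every point where this Jacobian is non-zero, the image of $du$ is the approximate tangent space of $D$. That space is spacelike and depends only on $u$. So we may use the de Sitter $(n-2)$--volume on $D$ in place of a Euclidean one, and the Jacobian is then $\kappa_2\cdots\kappa_{n-1}$.

For almost every $u$, the face $K\cap u^\perp$ is thus a complete geodesic. Its direction is $e_1$, and length on the fiber is $\cosh1$ times length on the face. Take for $\beta$ the image of the de Sitter volume of $D$ under $u\mapsto K\cap u^\perp$.
\end{proof}

We call $\beta$ the \emph{bending current}. For $n=3$ it measures the angle swept out by the support planes, so it is the bending measure of \cite{EpM}.

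\section*{\S2. Convex hulls of moving limit sets}

We recall the structure of the cusps \cite{Bw1}. The group $\Gamma$ has finitely many conjugacy classes of maximal parabolic subgroups $P$. For each of them there are upper half-space coordinates $(x,y,h)\in\R^k\times\R^m\times\R_{>0}$, with $k\ge1$ and $k+m=n-1$, in which $\gamma\in P$ acts by
\[
(x,y,h)\mapsto\bigl(A(\gamma)x+a_0(\gamma),\;R_0(\gamma)y,\;h\bigr).
\]
Here $A(\gamma)$ and $R_0(\gamma)$ are orthogonal, and the action on $\R^k$ is proper and cocompact. The coordinate $y$ is bounded on $K$. We scale the coordinates so that the horoballs $\{h\ge\frac12\}$ and their distinct translates are disjoint. The group $\Gamma$ acts cocompactly on the part of $K$ outside their interiors.

A \emph{deformation} is a family of homomorphisms $\rho_t:\Gamma\to\operatorname{Isom}(\HH^n)$, $t\in[0,t_0[$, such that $\rho_0$ is the inclusion and each $\rho_t(\gamma)$ has a right derivative at $0$. A dot denotes such a derivative. The deformation is \emph{axial} if for each $P$ there are isometries $c_t$, differentiable at $0$ with $c_0=\mathrm{Id}$, such that for all $\gamma\in P$
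\[
c_t^{-1}\rho_t(\gamma)c_t\,(x,y,h)=\bigl(A(\gamma)x+a_t(\gamma),\;R_t(\gamma)y,\;h\bigr).
\]

This condition holds whenever $P\cong\mathbb Z^k$ and all the $\rho_t(\gamma)$, $\gamma\in P$, are unipotent. Indeed, for a generator $\gamma$ the common fixed point is the image of $(\rho_t(\gamma)-\mathrm{Id})^2$, so it moves differentiably. Once it is sent to $\infty$, the group acts by translations, whose span also moves differentiably. This covers the cusp-preserving deformations of orientable $3$--manifolds. The non-orientable ones reduce to these by passing to the orientation cover.

Fix an axial deformation. From now on $t$ is small, and constants in $O(\ )$ depend only on the deformation and on the choices made in the next lemma.

\begin{lemma}
There are smooth maps $\varphi_t:\HH^n\to\HH^n$ and $Y:\HH^n\to\mathfrak{so}(n,1)$ with the following properties, where $X(q)=Y(q)q$.
\begin{enumerate}
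\item[(a)] We have $\varphi_t\gamma=\rho_t(\gamma)\varphi_t$ and $Y(\gamma q)=\gamma Y(q)\gamma^{-1}+\dot\rho_0(\gamma)\gamma^{-1}$. On compact sets, $\varphi_t=\mathrm{Id}+tX+o(t)$ in the $C^1$ topology.
\item[(b)] For $q\in N_2$, the Jacobian of $\varphi_t$ at $q$ is $1+O(t)$. There is an isometry $\iota$ with $\iota q=\varphi_tq$ and $d(\varphi_tp,\iota p)=O(t)$ for all $p\in K$ with $d(p,q)\le3$. If $q\in K$, then also $d\varphi_t-d\iota=O(t)$ at $q$.
\item[(c)] Given $R$, for $t$ small enough $\varphi_t$ is injective on every ball of radius $R$ centered in $N_2$.
\item[(d)] On each horoball $\{h\ge1\}$, the map $Y$ is the sum of a constant, an infinitesimal translation of $\R^k$, and an infinitesimal rotation of $\R^m$. The last two depend only on $x$, and have bounded derivatives in $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $P$, choose a smooth compactly supported $\chi\ge0$ on $\R^k$ whose $P$--translates sum to $1$. Put
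\[
\alpha_t(x)=\sum_{\gamma\in P}\chi(\gamma^{-1}x)\bigl(a_t(\gamma)-a_0(\gamma)\bigr).
\]
Let $\Theta_t(x)$ be the orthogonal factor in the polar decomposition of
\[
\sum_{\gamma\in P}\chi(\gamma^{-1}x)R_t(\gamma)R_0(\gamma)^{-1}.
\]
The norms of the derivatives of $\alpha_t$ and $\Theta_t$ are $P$--invariant, and are therefore $O(t)$. For $q=(x,y,h)$, let $\Phi^P_t(q)$ be the isometry
\[
(x',y',h')\mapsto c_t\bigl(x'+\alpha_t(x),\;\Theta_t(x)y',\;h'\bigr).
\]
It satisfies the rule $\Phi_t(\gamma q)=\rho_t(\gamma)\Phi_t(q)\gamma^{-1}$ for $\gamma\in P$. Use this rule to extend it from the horoball to all its translates.

Next choose a smooth $\chi_0\ge0$ on $\HH^n$ whose $\Gamma$--translates form a locally finite partition of unity. The matrix-valued map $\sum_\gamma\chi_0(\gamma^{-1}q)\rho_t(\gamma)\gamma^{-1}$ satisfies the same rule. Using a $\Gamma$--invariant cut-off function, form a convex combination $\Phi_t$ of these maps that equals $\Phi_t^P$ on each $\{h\ge1\}$. Let $\varphi_t(q)$ be the point of $\HH^n$ proportional to $\Phi_t(q)q$, and let $Y=\dot\Phi_0$. Properties (a) and (d) follow.

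On compact sets, (b) and (c) follow from (a). By equivariance it remains to check them deep in a cusp. There
\[
\varphi_t(x,y,h)=c_t\bigl(x+\alpha_t(x),\Theta_t(x)y,h\bigr),
\]
which is injective with Jacobian $1+O(t)$. Take $\iota=\Phi_t(q)$. If $p\in K$ and $d(p,q)\le3$, then $|x(p)-x(q)|=O(h)$ and $|y(p)|=O(1)$. So $c_t^{-1}\varphi_tp$ and $c_t^{-1}\iota p$ are at Euclidean distance $O(th)$, hence at hyperbolic distance $O(t)$. The estimate on $d\varphi_t$ follows in the same way from $|y|=O(1)$.
\end{proof}

An index $t$ will indicate the objects attached to $\rho_t(\Gamma)$.

\begin{lemma}
For $t$ small, $\rho_t$ is discrete and faithful, and the following hold.
\begin{enumerate}
\item[(a)] There are equivariant homeomorphisms $\xi_t:\Lambda\to\Lambda_t$ and a continuous map $v:\Lambda\to\R^{n,1}$ such that $\xi_t(z)=z+tv(z)+o(t)$, uniformly in $z$.
\item[(b)] On $N_2$ we have $\delta_t\circ\varphi_t=\delta+O(t)$.
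\item[(c)] The map $\varphi_t$ induces a diffeomorphism from $\{\delta<2\}/\Gamma$ onto an open subset of $M_t$ containing the $1$--neighborhood of $C_{M_t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_0,p_1,\dots$ be points at unit spacing along a geodesic of $K$, and put $p_j^t=\varphi_tp_j$. By Lemma 2(b), the $p_j^t$ form a broken geodesic with sides $1+O(t)$ and external angles $O(t)$.

Let $r_j=d(p_0^t,p_j^t)$, and let $\theta_j$ be the angle at $p_j^t$ between the outgoing side and the direction pointing away from $p_0^t$. Along a geodesic, $\sinh r\sin\theta$ is constant. Hence, if $\theta_j\le\frac12$,
\[
r_{j+1}\ge r_j+\tfrac12,\qquad\theta_{j+1}\le e^{-1/2}\theta_j+O(t).
\]
By induction, $\theta_j=O(t)$ and $r_j\ge j/2$. So $\varphi_t$ is a quasi-isometric embedding of $K$, and by Lemma 2(b) of $N_2$, with uniform constants. As $\Gamma$ is torsion-free, $\rho_t$ is discrete and faithful. Moreover $\varphi_t|_K$ extends to an equivariant homeomorphism $\xi_t:\Lambda\to\Lambda_t$.

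Suppose that the $p_j$ converge to $z\in\Lambda$, and let $z_j^t$ be the end point of the ray from $p_j^t$ through $p_{j+1}^t$. The rays from $p_j^t$ to $z_{j-1}^t$ and to $z_j^t$ both make an angle $O(t)$ with the radial direction. Their end points are therefore $O(te^{-r_j})$ apart as seen from $p_0^t$. Summing,
\begin{equation}
\angle_{p_0^t}\bigl(z_j^t,\xi_t(z)\bigr)=O(te^{-j/2}). \tag{5}
\end{equation}
Fix $p_0$. For each $j$, Lemma 2(a) gives $z_j^t=z+tv_j(z)+o(t)$ uniformly in $z$, with $v_j$ continuous. By (5), the $v_j$ converge uniformly to a map $v$ satisfying (a).

Now let $q\in N_2$, let $\iota$ be as in Lemma 2(b), and take $p_0=\pi q$. By (5) with $j=0$, the points $\xi_t(z)$ and $\iota z$ are $O(t)$ apart as seen from $\varphi_tq=\iota q$, for every $z\in\Lambda$. In the Klein model centered at this point, $K_t$ and $\iota K$ are therefore at Euclidean Hausdorff distance $O(t)$. Their Euclidean distances to the center are $\tanh\delta_t(\varphi_tq)$ and $\tanh\delta(q)$. This proves (b).

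Two points of $N_2$ with the same image are a bounded distance apart, so they are equal by Lemma 2(c). Thus $\varphi_t$ is an injective, proper local diffeomorphism on $N_2$. The connected set $\{\delta_t\le1\}$ meets $\varphi_t(N_2)$, and by (b) it misses $\varphi_t(\partial N_2)$. This proves (c).
\end{proof}

For $(p,u)\in\Sigma$, define
\[
w(p,u)=\max\Bigl\{\int_\Lambda\la u,v(z)\ra\,d\tau(z)\;:\;\tau\text{ a positive measure on }\Lambda,\ \int_\Lambda z\,d\tau=p\Bigr\}.
\]
This is the normal speed of $\partial K_t$, as the next lemma shows. Its speed relative to $\varphi_t$ is
\[
\omega(p,u)=w(p,u)-\la X(p),u\ra .
\]

\begin{lemma}
If $q=\cosh r\;p+\sinh r\;u$ lies outside $K$, then
\[
\frac d{dt^+}\,\delta_t(\varphi_tq)\Big|_{t=0}=\la X(q),\nabla\delta\ra-w(p,u).
\]
If $q$ is interior to $K$, this derivative is $0$. The function $\omega$ is Borel, bounded and $\Gamma$--invariant.
\end{lemma}

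\begin{proof}
We use Danskin's argument \cite{Dan}. For a probability measure $\tau$ on $\Lambda$, let $f_t(\tau)$ be the distance from $\varphi_tq$ to the point proportional to $\int\xi_t\,d\tau$. Then $\delta_t(\varphi_tq)=\min f_t$. For small $t$, the minimum is attained in the weakly compact set $\{f_0\le r+1\}$. On this set, Lemma 3(a) gives $f_t=f_0+t\dot f_0+o(t)$ uniformly, with $f_0$ and $\dot f_0$ continuous.

Let $c$ be the least value of $\dot f_0$ among the minimizers of $f_0$. Testing at such a minimizer gives $\min f_t\le\min f_0+tc+o(t)$. Conversely, if $\tau_t$ minimizes $f_t$, then $\min f_t\ge\min f_0+t\dot f_0(\tau_t)+o(t)$, and every limit of the $\tau_t$ minimizes $f_0$. So $\min f_t$ has right derivative $c$.

After rescaling, the minimizers of $f_0$ are the measures with $\int z\,d\tau=p$. For these, the first variation of distance is $\la X(q),\nabla\delta\ra-\int\la u,v\ra\,d\tau$. This proves the formula.

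An interior point of $K$ is interior to the hull of finitely many points of $\Lambda$. It therefore satisfies $\varphi_tq\in K_t$ for small $t$.

Finally, the derivative is a $\Gamma$--invariant Borel function of $q$, and is bounded on $N_2$ by Lemma 3(b). It tends to $-\omega(p,u)$ as $r\to0$.
\end{proof}

\section*{\S3. Proof of the main theorem}

The strain of $X$ is the quadratic form
\[
\varepsilon(e)=\la\nabla_eX,e\ra=\la dY(e)p,e\ra,\qquad e\in T_p\HH^n.
\]
It is $\Gamma$--invariant, and it is bounded on $K$ by Lemma 2(b). Define the \emph{stretching} of order $j$ by
\begin{equation}
S_j=\int T_j(\varepsilon)+(j+1)\int\omega\,\mu_{j+1}. \tag{6}
\end{equation}

To explain the name, consider a moving polyhedron of fixed combinatorial type. The volume of a face $F$ of codimension $2$ varies by the integral of the trace of $\varepsilon$ on $F$, plus the flux through $\partial F$ of the velocity relative to $X$. With weights $\theta(F)$, the first terms add up to $\int T_1(\varepsilon)$. The second ones add up to $2\int\omega\,\mu_2$. Indeed, around a face of codimension $3$, the outer conormals $\nu_F$ satisfy $\sum\theta(F)\nu_F=2\int u\,du$, where the integral is over the spherical polygon of normals. So $S_1=\sum\theta(F)\frac d{dt}\vol(F)$.

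The Main Theorem is the second identity of (8) below.

\begin{theorem}
Along an axial deformation, $V_t$ and all the $W_j(t)$ have right derivatives $\dot V_0$ and $\dot W_j$ at $t=0$. They satisfy
\begin{equation}
\dot V_0=\int_{C_M}\dv X+\int\omega\,\mu_0 \tag{7}
\end{equation}
and, for $2\le j\le n-1$,
\begin{equation}
\dot W_0=S_0,\qquad \dot W_1-S_1=(n-1)\dot V_0,\qquad \dot W_j-S_j=\frac{n-j}{j-1}\,S_{j-2}. \tag{8}
\end{equation}
\end{theorem}

\begin{proof}
Let $U_t(F)=\int_{M_t}F(\delta_t)$. By Lemma 3(c), this is the integral over $N_2/\Gamma$ of $F(\delta_t\circ\varphi_t)$ times the Jacobian of $\varphi_t$. The difference quotients of this integrand are bounded, by Lemmas 2(b) and 3(b). By Lemma 4 they converge outside the null set $\partial K$. Dominated convergence gives
\begin{equation}
\dot U_0(F)=\int_MF(\delta)\dv X+\int_{M-C_M}F'(\delta)\bigl(\la X,\nabla\delta\ra-w\bigr). \tag{9}
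\end{equation}
By (3), each of $V_t$ and $W_j(t)$ equals $U_t(F)$ for a suitable $F$ independent of $t$. So their right derivatives exist.

To compute them, we replace $X$ by a field that agrees with a single Killing field along each normal ray. Put $\widehat Y=Y\circ\pi$ and $\widehat X(q)=\widehat Y(q)q$. These are locally Lipschitz. Define a vector field $Z$ by
\[
\la Z,e\ra=\sum_{a}\la d\widehat Y(e_a)e,e_a\ra ,
\]
where $(e_a)$ is any orthonormal basis of $T_q\HH^n$. Since $\widehat Y$ is skew, we also have $\dv\widehat X=\sum_a\la d\widehat Y(e_a)q,e_a\ra$. By Lemma 2(a), the fields $Z$ and $X-\widehat X$ and the function $\dv\widehat X$ are $\Gamma$--invariant. Outside $K$,
\[
\la\widehat X,\nabla\delta\ra=(\cosh^2r-\sinh^2r)\la Y(p)p,u\ra=\la X(p),u\ra .
\]
Finally, put $\eta(e)=\la dY_p(e)u,e\ra$ on $\Sigma$.

\begin{lemma}
The functions $|Z|$ and $\dv\widehat X$ are integrable on $N_1/\Gamma$, and the measures $T_j(\eta)$ are finite on $\Sigma/\Gamma$. Moreover,
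\begin{equation}
\begin{gathered}
\int_M\dv\bigl(F(\delta)(X-\widehat X)\bigr)=0,\\
(n-1)\int_MF(\delta)\dv\widehat X=-\int_{M-C_M}F'(\delta)\la Z,\nabla\delta\ra .
\end{gathered}\tag{10}
\end{equation}
\end{lemma}

\begin{proof}
At almost every $q$, choose the $e_a$ so that $d\pi(e_a)=\ell_ae_a$ with $0\le\ell_a\le1$. This is possible by (1) outside $K$, and trivially inside $K$. Let $p=\pi q$, and measure vectors of $\R^{n,1}$ by the norm $|e|^2=\la e,e\ra+2\la e,p\ra^2$. By skewness and (1), all the integrability claims follow from that of
\[
G=\sum_a\ell_a\,|dY_p(e_a)e_a|
\]
on $N_1/\Gamma$, where terms with $\ell_a=0$ are omitted. Since $G$ is locally bounded, only the cusps matter.

In a cusp, write $\R^{n,1}=\R^{k+1,1}\oplus\R^m$, where rotations of $y$ act on the second factor. The projection $\Pi$ to this factor satisfies $\Pi q=y/h$. A unit vector $e$ has Euclidean length $h$. So by Lemma 2(d), $dY(e)$ is the sum of a translation of Euclidean size $O(h)$, which has norm $O(1)$ at $p$, and a rotation of $\R^m$ of size $O(h)$. Hence
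\[
G=O\Bigl(1+h\sum_a\ell_a|\Pi e_a|\Bigr).
\]

Consider the $P$--invariant vector field $\zeta(q)=\Pi p+\la\Pi p,q\ra q$. As $y$ is bounded on $K$, on $N_2$ we have
\[
|\zeta|=O(1/h),\qquad \dv\zeta=\sum_a\ell_a|\Pi e_a|^2+n\la\Pi p,q\ra=\sum_a\ell_a|\Pi e_a|^2+O(1/h).
\]
Let $A_L=\{\delta\le1,\ L\le h\le2L\}/P$. Take a cut-off function with bounded gradient that equals $1$ on $A_L$ and is supported in $\{\delta\le2,\ L/2\le h\le4L\}/P$. Since $|y|=O(h)$ there, this support has volume $O(L^{-k})$. Integrating $\dv\zeta$ against the cut-off function gives
\[
\int_{A_L}\sum_a\ell_a|\Pi e_a|^2=O(L^{-k-1}).
\]
By the Cauchy--Schwarz inequality, $\int_{A_L}G=O(L^{1/2-k})$. As $k\ge1$, this is summable over $L=2^i$. So $G$ is integrable.

Let $\chi_L$ be a cut-off function on $M$ with bounded gradient. We take it equal to $1$ except in the cusps, where it is a function of $h$ that drops to $0$ between $L$ and $2L$. The first integrand in (10) is integrable, since $\dv X$ and $\la X-\widehat X,\nabla\delta\ra$ are bounded on $N_1$ by Lemmas 2--4. Deep in the cusps, $X-\widehat X$ is horizontal on $N_1$ by Lemma 2(d), so it is orthogonal to $\nabla\chi_L$. The integral against $\chi_L$ therefore vanishes. Letting $L\to\infty$ gives the first identity.

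For the second one, we claim that $\dv Z=(n-1)\dv\widehat X$ as distributions. This identity is local and linear in $\widehat Y$, so by smoothing we may assume that $\widehat Y$ is smooth. Take a frame $(e_a)$ whose covariant derivative vanishes at $q$. Its derivative in $\R^{n,1}$ at $q$ is $de_a(e_b)=\la e_a,e_b\ra q$. Then
\[
\dv Z=\sum_{a,b}\la\nabla^2\widehat Y(e_b,e_a)e_b,e_a\ra+n\sum_a\la d\widehat Y(e_a)q,e_a\ra+\sum_a\la d\widehat Y(e_a)e_a,q\ra .
\]
The first sum vanishes, because the Hessian is symmetric and takes skew values. The other two terms are $n\dv\widehat X$ and $-\dv\widehat X$. This proves the claim. Now test it against $\chi_LF(\delta)$ and let $L\to\infty$.
\end{proof}

We return to Theorem 5. Put
\[
E_j=\int T_j(\varepsilon),\qquad E'_j=\int T_j(\eta),\qquad \omega_j=\int\omega\,\mu_j .
\]
Outside $K$, formula (1) gives
\begin{align*}
\dv\widehat X&=\sum_i\frac{\lambda_i}{J_i}\bigl(\cosh r\;\varepsilon(e_i)+\sinh r\;\eta(e_i)\bigr),\\
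\la Z,\nabla\delta\ra&=\sum_i\frac{\lambda_i}{J_i}\bigl(\sinh r\;\varepsilon(e_i)+\cosh r\;\eta(e_i)\bigr).
\end{align*}
Multiplying by $\prod J_i$ and using (2), we obtain
\begin{equation}
\begin{aligned}
\int_MF(\delta)\dv\widehat X&=F(0)\int_{C_M}\dv X+\sum_j(E_j+E'_{j-1})I_j(F),\\
\int_{M-C_M}F'(\delta)\la Z,\nabla\delta\ra&=\sum_j(E'_j+E_{j-1})I_j(F').
\end{aligned}\tag{11}
\end{equation}

By the first identity of (10), formula (9) becomes
\[
\dot U_0(F)=\int_MF(\delta)\dv\widehat X-\sum_j\omega_jI_j(F').
\]
Expand this by (11) and (4), and compare coefficients with the derivative of (3). The coefficient of $F(0)$ gives (7). That of $I_j(F)$ gives
\[
\dot W_j-S_j=E'_{j-1}+(n-j)\,\omega_{j-1}.
\]

Now expand the second identity of (10) in the same way. The coefficient of $F(0)$ gives $E'_0=(n-1)\int_{C_M}\dv X$. Together with (7), this proves the first two formulas of (8). The coefficient of $I_j(F)$ gives
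\[
(n-1)(E_j+E'_{j-1})=(n-j)(E'_{j-1}+E_{j-2})+(j+1)(E'_{j+1}+E_j).
\]
With $D_j=(j-1)E'_{j-1}-(n-j)E_{j-2}$, this reads $D_j=D_{j+2}$. Since $D_0=D_1=0$, all the $D_j$ vanish. For $j\ge2$ we conclude that
\[
(j-1)(\dot W_j-S_j)=(n-j)\bigl(E_{j-2}+(j-1)\omega_{j-1}\bigr)=(n-j)S_{j-2}. \qedhere
\]
\end{proof}

The identities (8) can be summarized by introducing
\begin{equation}
Q_0=W_0,\qquad Q_1=W_1-(n-1)V,\qquad Q_j=W_j-\frac{n-j}{j-1}\,Q_{j-2}. \tag{12}
\end{equation}
They say that $\dot Q_j=S_j$. In particular the $S_j$, and hence $\vol_0(\dot b_0)$, do not depend on the choice of $\varphi_t$.

\begin{remark}
For $n=4$, we have $W_3\equiv0$ and $S_3=0$, so the case $j=3$ of (8) gives $S_1=0$. This reflects the fact that ideal polygons have constant area. The Main Theorem then reads $\dot V_0=\frac13\dot W_1$.
\end{remark}

Let $w^-$ be defined like $w$, with a minimum in place of the maximum.

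\begin{corollary}
Suppose that an axial deformation is defined for $t$ of both signs, with $\rho_t$ and the $c_t$ differentiable at $0$. Then
\[
\frac{dV_t}{dt^+}\Big|_{t=0}-\frac{dV_t}{dt^-}\Big|_{t=0}=\int(w-w^-)\,\mu_0\;\ge\;0 .
\]
In particular, $V_t$ is differentiable at $0$ if $\mu_0$--almost every face $K\cap u^\perp$ is an ideal simplex.
\end{corollary}

\begin{proof}
Apply (7) to $\rho_t$ and to $\rho_{-t}$. For the latter, $X$, $v$ and $w$ are replaced by $-X$, $-v$ and $-w^-$. If the face is a simplex, only one measure $\tau$ satisfies $\int z\,d\tau=p$, so $w=w^-$.
\end{proof}

When $\Gamma$ is a cocompact lattice of a hyperplane, this integral is twice the volume of the co-Minkowski convex core studied by Barbot and Fillastre \cite{BaF}.

\section*{\S4. The length of the bending current}

Let $\beta$ be a $\Gamma$--invariant measure on the set of geodesics with end points in $\Lambda$. Use $\xi_t$ to move these end points to $\Lambda_t$. The \emph{length} $l_t(\beta)$ is the total mass, in the quotient $M_t$, of the integral against $\beta$ of arc length on the resulting geodesics. We view the bending current $\beta_t$ of $M_t$ as such a measure, again through $\xi_t$. By Lemma 1, $l_t(\beta_t)=W_{n-2}(t)$.

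The first formula below is the Dual Theorem.

\begin{theorem}
Along an axial deformation, the following right derivatives at $0$ exist and satisfy
\[
\frac d{dt^+}l_t(\beta_0)=S_{n-2}=\dot Q_{n-2},\qquad \frac d{dt^+}l_0(\beta_t)=\dot W_{n-2}-S_{n-2}.
\]
In particular, if $n=3$, then $\vol_0(\dot b_0)=\frac d{dt^+}l_0(b_t)$.
\end{theorem}

\begin{proof}
Let $g$ be a geodesic with end points in $\Lambda$ and unit tangent vector $e$. By Lemma 2(b) and (5), the curve $\varphi_t(g)$ is $O(t)$--close to the geodesic $\xi_t(g)$, both in position and in direction. Projecting it to $\xi_t(g)$ gives an equivariant diffeomorphism $g\to\xi_t(g)$, of derivative $|d\varphi_t(e)|+O(t^2)$. Let $\nu_\beta$ be the measure $\beta\times ds$ on the space of tangent lines of $M$. Then
\begin{equation}
\frac{l_t(\beta)-l_0(\beta)}t=\int\varepsilon_t\,d\nu_\beta, \tag{13}
\end{equation}
where the functions $\varepsilon_t$ are independent of $\beta$, are uniformly bounded, and converge to $\varepsilon$ on compact sets.

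For $\beta=\beta_0$, the limit of (13) is $\int T_{n-2}(\varepsilon)$ by Lemma 1. This equals $S_{n-2}$ because $\mu_{n-1}=0$. The first formula follows.

For the second one, it suffices to show that (13) has the same limit for $\beta=\beta_t$. Let $\psi$ be a compactly supported continuous field of quadratic forms on $\HH^n$, extended to symmetric bilinear forms on $\R^{n,1}$. For $F$ supported in $]0,1[$, formulas (1) and (2) give
\[
\int_{\HH^n}F(\delta_t)\sum_a\psi_{\pi_tq}\bigl(d\pi_t(e_a),e_a\bigr)=\sum_jI_j(F/\cosh)\int_{\Sigma_t}T_j(\psi).
\]
As $t\to0$, the maps $\delta_t$ and $\pi_t$ converge locally uniformly. The $\pi_t$ are $1$--Lipschitz, so $d\pi_t$ converges weakly. Hence the left side converges, and by linear independence so does each $\int_{\Sigma_t}T_j(\psi)$.

Take $j=n-2$, and use Lemma 1 and the diffeomorphisms above. We find that $\int\psi\,d\nu_{\beta_t}\to\int\psi\,d\nu_{\beta_0}$ for every compactly supported continuous field of quadratic forms on $M$. The total masses $l_0(\beta_t)=(1+O(t))W_{n-2}(t)$ also converge to $l_0(\beta_0)$, so no mass escapes into the cusps. Therefore $\int\varepsilon_t\,d\nu_{\beta_t}\to\int\varepsilon\,d\nu_{\beta_0}$.
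\end{proof}

\begin{remark}
In \cite{Bo1}, lengths are measured on the surface $\partial C_M$ rather than in $M$. That is, $l_0(\dot b_0)$ is the right derivative of $l_{m_0}(b_t)$, where $m_t$ is the hyperbolic metric of $\partial C_{M_t}$. This makes no difference; compare \cite{Maz}.

Indeed, $\Delta(t,b)=l_{m_t}(b)-l_t(b)$ is non-negative, and it vanishes for $b=b_t$. By \cite{Bo2}, $m_t$ is differentiable and $b_t$ is continuous. Together with the proof above, this shows that
\[
\Delta(t,b_0)-\Delta(0,b_0)\quad\text{and}\quad\Delta(t,b_t)-\Delta(0,b_t)
\]
are both $ct+o(t)$ for the same constant $c$. The first is non-negative and the second is non-positive. So $c=0$, and $l_{m_0}(b_t)-l_0(b_t)=o(t)$. The case $n=3$ of the Main Theorem is thus Bonahon's theorem.
\end{remark}

\section*{\S5. Deformations that are not axial}

Bowditch \cite{Bw2} showed that, for $n\ge4$, geometric finiteness need not be stable under type-preserving deformations. In the examples below it is preserved, and the Main Theorem still fails. The second example imitates, with screw motions, J\o rgensen's cyclic groups whose geometric limit has rank $2$; see \cite{JoM}.

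\begin{theorem}
There are deformations $\rho_t$, real analytic in $t$ and discrete, faithful and geometrically finite for all small $t\ge0$, with $V_0=0$ and the following properties for some $c>0$.
\begin{enumerate}
\item[(a)] For $n=3$: one has $V_t\ge c\sqrt t$.
\item[(b)] For each $n\ge4$: all the $\rho_t$ have the same parabolic elements, and $V_t\ge c$ for $t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $D\subset\R^{n-1}$ be the closed ball of radius $\frac14$ about $0$. Let $G$ be a Schottky group whose defining balls lie in the interior of $D$. We will choose isometries $\gamma_t$ all of whose non-trivial powers move $D$ off itself. By Klein combination, $\gamma_t$ and $G$ then generate a geometrically finite free product $\mathbb Z*G$. This defines $\rho_t$. In both cases $\rho_0$ will preserve a hyperplane, so that $V_0=0$.

(a) Let $G$ be generated by a real hyperbolic element fixing $0$, and let
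\[
\gamma_t=\exp\begin{pmatrix}0&1\\2it&0\end{pmatrix},\qquad\lambda=(1+i)\sqrt t .
\]
For $t>0$, the substitution $z=\tanh(\lambda\zeta)/\lambda$ turns $\gamma_t$ into $\zeta\mapsto\zeta+1$, where $\zeta$ is defined modulo $\pi i/\lambda$. For small $t$, the disk $D$ lies in $\{|\zeta|\le\frac13\}$ and $\pi i/\lambda$ has large imaginary part. So the condition on $D$ holds.

In the M\"obius coordinate $(1+\lambda z)/(1-\lambda z)=e^{2\lambda\zeta}$, the limit set contains the points $e^{2\lambda j}$, $j\in\mathbb Z$. As $t\to0$, they become dense in the spiral $\{e^{(1+i)s}:s\in\R\}$, which is not contained in a circle. So, in the corresponding half-space model, $K_t$ contains a fixed ball $B$.

The isometry $\gamma_t$ moves the points of $B$ by $O(\sqrt t)$. By the Margulis Lemma, only its powers can map $B$ to a ball meeting $B$. Its translation length is $2\sqrt t$, so $O(t^{-1/2})$ of them do. Hence $V_t\ge c\sqrt t$.

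(b) Write $\R^{n-1}=\mathbb C\times\R\times\R^{n-4}$, and let
\[
\gamma_t(z,s,y)=(e^{it}z+1,\;s+t,\;y).
\]
This is parabolic for every small $t\ge0$. For $t>0$,
\[
\gamma_t^j(0)=\Bigl(\frac{e^{ijt}-1}{e^{it}-1},\;jt,\;0\Bigr).
\]
For $j\ne0$ this point has norm at least $1$: use the first coordinate if $|jt|\le\pi$, and the second otherwise. So the condition on $D$ holds. The parabolic elements are exactly the conjugates of the non-trivial powers of $\gamma_t$.

Choose $G$ so that it preserves the hyperplane $\{s=0\}$ and its limit set contains the vertices of a non-degenerate ideal $(n-1)$--simplex. For $j=\lfloor2\pi/t\rfloor$, the ball $\gamma_t^j(D)$ lies in a fixed compact subset of $\{s>0\}$, and it contains limit points. So $K_t$ contains an ideal $n$--simplex from a compact family of non-degenerate ones. It therefore contains a ball $B_t$ of fixed radius lying in a fixed compact set.

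Take a small ball of $D$ that avoids the Schottky balls. The half-space of $\HH^n$ that it bounds is disjoint from all its translates, for every $t$. By comparing volumes, the number of group elements mapping $B_t$ to a ball that meets $B_t$ is bounded independently of $t$. Hence $V_t\ge c$.
\end{proof}

\end{document}
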